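\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\DeclareMathOperator{\Supp}{Supp}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\mld}{mld}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\dv}{div}
\numberwithin{equation}{subsection}
\newtheorem{thm}[subsection]{Theorem}
\newtheorem{cor}[subsection]{Corollary}
\newtheorem{lem}[subsection]{Lemma}
\newtheorem{prop}[subsection]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[subsection]{Definition}
\newtheorem{rem}[subsection]{Remark}
\newcommand{\C}{\mathbb C}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\cO}{\mathcal O}
\newcommand{\cJ}{\mathcal J}
\newcommand{\bir}{\dashrightarrow}
\newcommand{\nvol}{\widehat{\vol}}
\newcommand{\rddown}[1]{\left\lfloor{#1}\right\rfloor}

\title{Termination of a special LMMP without scaling}
\author{Claude}
\date{Autonomous unpublished manuscript}

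\begin{document}

\begin{abstract}
Let $(X/Z,B+A)$ be an lc pair such that $K_X+B+A\sim_\R 0/Z$ and $(X/Z,B)$ is klt. We show that every LMMP$/Z$ on $K_X+B$ terminates, however the extremal rays are chosen, if the general fibre is rationally connected and no lc centre dominates $Z$. This is one case of a termination criterion that holds in all dimensions, involves only an open subset of $X$, and has a version for dlt pairs. The criterion also covers every klt pair whose generic fibre is rationally connected and of Calabi--Yau type, with no condition on the boundary or on the degenerate fibres.
\end{abstract}

\maketitle

\section{\textbf{Introduction}}

The ground field is $\C$. Let $(X/Z,B+A)$ be an lc pair with rational coefficients such that $A$ is $\Q$-Cartier and $K_X+B+A\sim_\Q0/Z$. Birkar \cite[Theorem 1.1]{B12} and Hacon--Xu \cite{HX} constructed lc flips by showing that $(X/Z,B)$ has a good log minimal model or a Mori fibre space. In the $\Q$-factorial dlt case, Birkar's theorem also says that an LMMP$/Z$ on $K_X+B$ terminates if it is run \emph{with scaling of an ample divisor}. Recent preprints give good log minimal models and Mori fibre spaces without any hypothesis involving $A$ \cite{O1,Ab}, and termination with scaling follows from \cite[Theorem 1.9]{B12}. They leave open the termination of an LMMP whose rays are chosen freely. We prove it under a condition on the complement of the boundary.

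\begin{defn}\label{d-adm}
A normal projective variety $F$ over a field of characteristic zero is \emph{of Calabi--Yau type} if there is a klt pair $(F,\Gamma_F)$ with $K_F+\Gamma_F\sim_\Q0$. A normal variety $U$ over $Z$ is \emph{admissible}$/Z$ if $U\to Z$ factors as $U\to T\to Z$ so that

$\bullet$ $U\to T$ is dominant and $T\to Z$ is an affine morphism, and

$\bullet$ the generic fibre of $U\to T$ has a birational map, contracting no divisor, to a geometrically rationally connected variety $F$ of Calabi--Yau type over $\C(T)$.

We allow $F$ to be a point.
\end{defn}

\begin{thm}\label{t-main}
Let $(X/Z,B+A)$ be an lc pair, where $B,A\ge0$ are $\R$-divisors and $K_X+B+A\sim_\R0/Z$. Suppose that $X\setminus\Supp(B+A)$ is admissible$/Z$. Then every LMMP$/Z$ on $K_X+B$ terminates in each of the following cases:

$(1)$ $(X/Z,B)$ is klt;

$(2)$ $(X/Z,B)$ is $\Q$-factorial dlt, and $S\setminus\Supp\Delta_S$ is admissible$/Z$ for each lc centre $S$ of $(X/Z,B)$, where $K_S+\Delta_S=(K_X+B+A)|_S$.
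\end{thm}

In particular, scaling is unnecessary in the ``vertical case'' of \cite{B12} when $(X/Z,B)$ is klt and the fibres are rationally connected.

\begin{cor}\label{c-vertical}
Let $(X/Z,B+A)$ be an lc pair with $B,A\ge 0$ and $K_X+B+A\sim_\R0/Z$, and let $(X/Z,B)$ be klt. Suppose that $X\to Z$ is a contraction with rationally connected general fibres, and that no lc centre of $(X/Z,B+A)$ dominates $Z$. Then every LMMP$/Z$ on $K_X+B$ terminates.
\end{cor}

Both statements are deduced in section 6 from the next one, in which $A$ no longer appears.

\begin{thm}\label{t-klt}
Let $(X/Z,B)$ be a klt pair. Let $E\ge0$ be an $\R$-divisor with
$$
E\sim_\R tK_X+D/Z,
$$
where $t\in\R$ and $D$ is an $\R$-divisor supported in $\Supp B$. If $X\setminus\Supp E$ is admissible$/Z$, then every LMMP$/Z$ on $K_X+B$ terminates.
\end{thm}

Taking $E=0$ and $T=Z$ gives termination for \emph{every} klt pair whose generic fibre is rationally connected and of Calabi--Yau type. Here $K_X+B$ need not be pseudo-effective$/Z$, and $X$ need not be of Calabi--Yau type over $Z$. At the other extreme, if $B$ or $K_X+B$ is big$/Z$, we can take $E$ big$/Z$ and $U\to T$ birational. This recovers the termination theorem of Hashizume \cite{H}, though not his bound on the number of steps.

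\begin{rem}
The statement one would like is Theorem \ref{t-main} without admissibility, and we do not prove it. Our method does not reach degenerations of non-uniruled Calabi--Yau varieties. Nor does it reach non-klt projective Calabi--Yau pairs with $\kappa(-K_X)=0$.
\end{rem}

The main new ingredient is the following inequality, proved in section 5. It holds on all $\Q$-factorial birational models at once, whatever their singularities. The notation is explained in section 2.

\begin{thm}\label{t-vol}
Let $g\colon(Y,\Gamma)\to T$ be a Calabi--Yau fibration with rationally connected general fibres, where $Y$ is $\Q$-factorial of dimension $n\ge2$. Let $R$ be the pullback to $Y$ of a hyperplane section of $T$. Then there is $c>0$ with the following property. If $X$ is a $\Q$-factorial variety birational to $Y$, and $v$ is a divisorial valuation centred at a closed point of $X$, then
$$
\vol_X(v)\cdot\Big(a(v,Y,\Gamma)+v(R_X)+\sum_P a(P,Y,\Gamma)\,v(P)\Big)^n\ge c,
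$$
where $P$ runs over the prime divisors on $X$ that are exceptional$/Y$.
\end{thm}

We close with the earlier work nearest to ours. Termination without scaling is known for klt pairs with big boundary or of general type \cite{H}, for lc pairs whose boundary contains an ample divisor \cite{HH}, and for projective lc fourfolds with rational boundary \cite{O2}. Shokurov \cite{S} reduced termination to the ACC and the lower semicontinuity of minimal log discrepancies, and Landi \cite{La} has proved the latter. The idea of replacing the ACC by a bound on local volumes, obtained by counting sections of a big divisor, is due to Han, Qi and Zhuang \cite{HQZ}. Section 3 only assembles these ideas. Section 4 uses towers of Fano type fibrations as in \cite{BDS,B23}. Its result is a relative companion of the cone conjecture and boundedness theorems for rationally connected Calabi--Yau pairs in \cite{Co}. We use neither \cite{Co} nor abundance.

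\section{\textbf{Preliminaries}}

\subsection*{\textbf{Notation and basic definitions}}
Pairs $(X/Z,B)$ are as in \cite{B12}; in particular, $X\to Z$ is a projective morphism of normal quasi-projective varieties. A step of an LMMP replaces a pair by its lc model over the birational contraction of a negative extremal ray.

We identify a prime divisor over $X$ with its valuation $v$. We write $a(v,X,B)$ for its log discrepancy, and put $a(v,X)=a(v,X,0)$. If $D$ is an $\R$-Cartier divisor on a projective variety birational to $X$, its \emph{trace} on $X$ is $D_X=\sum_P\ord_P(D)P$, where $P$ runs over the prime divisors on $X$. If $v$ is centred at a closed point $x$ and $n=\dim X$, then
$$
\vol_X(v)=\lim_{m\to\infty}\frac{n!}{m^n}\dim_\C\cO_{X,x}/\{\phi\mid v(\phi)\ge m\}.
$$
For $X$ klt, the \emph{local volume} $\nvol(x,X)$ is the infimum of $a(v,X)^n\vol_X(v)$ over such $v$. Divisorial valuations suffice here by \cite{LX}.

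A \emph{Calabi--Yau fibration} $g\colon(Y,\Gamma)\to T$ consists of a projective klt pair with rational coefficients and a contraction such that $K_Y+\Gamma\sim_\Q g^*\Lambda$ for some $\Q$-Cartier divisor $\Lambda$. If $T$ is a point, its hyperplane section is $0$.

A quantity is \emph{bounded} if it is bounded in terms of the data fixed in the statement being proved. The letter $C$ denotes a bounded constant, which may grow from line to line. Degrees are taken with respect to the very ample divisor at hand. If $W$ is smooth and projective, multiplicities of a divisor $D\ge0$ are at most $\deg D$, so
\begin{equation}\label{e-izumi}
v(D)\le(\deg D)\,a(v,W).\tag{I}
\end{equation}

\subsection*{\textbf{Results quoted from the literature}}

\begin{thm}[\cite{La}]\label{t-lsc}
For a $\Q$-factorial klt pair $(X,B)$, the function $x\mapsto\mld(x,X,B)$ on closed points is lower semicontinuous. In particular, it is at most $\dim X$.
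\end{thm}

\begin{thm}[{\cite[Corollary 1.4]{XZ}}]\label{t-index}
On an $n$-dimensional klt germ $x\in X$, every $\Q$-Cartier Weil divisor has Cartier index at most $n^n/\nvol(x,X)$.
\end{thm}

\begin{thm}[{\cite[Theorem 1.3]{B22}}]\label{t-ft}
Fix $d,r$ and $\epsilon>0$. Let $\pi\colon(V,\Gamma)\to S$ be an $\epsilon$-lc Calabi--Yau fibration with $\dim V\le d$, with $-K_V$ big$/S$, and with the non-zero coefficients of $\Gamma$ at least $\epsilon$. Write $K_V+\Gamma\sim_\Q\pi^*\Lambda_S$. Let $H_S$ be very ample with $H_S^{\dim S}\le r$ and $H_S-\Lambda_S$ ample. Then $V$ has a very ample divisor $H$ such that $H-\pi^*H_S$ is ample and both $H^{\dim V}$ and $\deg\Supp\Gamma$ are bounded.
\end{thm}

To get this form, apply the cited theorem after adding to $\Gamma$ half of a general member of $|\pi^*H_S|$, and then add $\pi^*H_S$ to the resulting polarisation. The graphs of the morphisms $\pi$ then have bounded degree. So if $\pi$ is birational, its exceptional divisor and the image of that divisor have bounded degree.

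\begin{thm}[\cite{B23}]\label{t-base}
Fix $d$ and $\epsilon>0$.

$(1)$ There is $\delta>0$ such that, for each $\epsilon$-lc Calabi--Yau fibration $(V,\Gamma)\to S$ with $\dim V\le d$ and $-K_V$ big$/S$, the discriminant b-divisor has coefficients at most $1-\delta$.

$(2)$ The rationally connected $\epsilon$-lc projective varieties $F$ with $\dim F\le d$ and $K_F\sim_\Q0$ are bounded up to isomorphism in codimension one.
\end{thm}

By $(2)$ and \cite[Lemma 2.24]{B19}, the log discrepancies of these $F$ lie in $\frac1I\Z$ for a bounded integer $I$.

\begin{thm}[\cite{BFMT}]\label{t-bsa}
The moduli b-divisor of a Calabi--Yau fibration is b-semiample. The same holds for any lc-trivial fibration whose boundary is effective over the generic point.
\end{thm}

\section{\textbf{From local volumes to termination}}

The next proposition is Shokurov's argument \cite{S}, used as in \cite{HQZ}. We include the proof because $Z$ need not be projective.

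\begin{prop}\label{p-term}
Let $X_i\bir X_{i+1}/Z_i$ be a sequence of log flips$/Z$ of $\Q$-factorial klt pairs $(X_i/Z,B_i)$. Suppose there is $c>0$ such that $\nvol(x,X_i)\ge c$ for all $i$ and all closed points $x\in X_i$. Then the sequence is finite.
\end{prop}

\begin{proof}
\emph{Step 1.} Suppose not, and put $n=\dim X_i$. By Theorem \ref{t-index}, one integer makes every Weil divisor on every $X_i$ Cartier. By the uniform rational polytopes of \cite[Theorem 5.6]{HLS}, $B_1$ is a convex combination of finitely many rational boundaries whose transforms are lc on every $X_i$. Hence the log discrepancies of all the $(X_i,B_i)$ take only finitely many values in $[0,n]$.

Let $F_i\subset X_i$ and $F_i^+\subset X_{i+1}$ be the flipping and flipped loci. They are the preimages of one closed subset of $Z_i$. Let $\alpha_i$ be the least log discrepancy of a divisor with centre in $F_i$. Theorem \ref{t-lsc} gives $\alpha_i\le n$. After truncating the sequence, there is $\alpha$ such that $\alpha_i\ge\alpha$ for all $i$, with equality infinitely often.

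Choose $d$ and $e$ such that, for infinitely many $i$, the locus $F_i$ contains a $d$-dimensional subvariety $V_i$ which has minimal log discrepancy $\alpha$ at its generic point and an $e$-dimensional image in $Z$.

\emph{Step 2.} By Theorem \ref{t-lsc}, the closed points with $\mld(x,X_i,B_i)\le\alpha+d$ form a closed set $W_i$. At a general closed point of a subvariety $V$, the minimal log discrepancy exceeds the one at the generic point by exactly $\dim V$ \cite{A99}. Also, a flip strictly increases the log discrepancies of divisors centred in $F_i$. It follows that
$$
V_i\subseteq W_i\cap F_i,\qquad \dim(W_{i+1}\cap F_i^+)<d,\qquad W_i\setminus F_i\simeq W_{i+1}\setminus F_i^+.
$$
Cut every $W_i$ with the pullbacks of the same $e$ very general hyperplane sections of $Z$. Call the result $W_i'$, and put $m=d-e$. Then $\dim(W_{i+1}'\cap F_i^+)<m$ for all $i$. For infinitely many $i$, the set $W_i'\cap F_i$ contains an $m$-dimensional subvariety $V_i'$ of a fibre over $Z$.

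Let $\mathcal A_i\subseteq H_{2m}(W_i',\Q)$ be spanned by the $m$-dimensional subvarieties of fibres over $Z$. Excision for the proper maps to $Z_i$ gives
$$
H_{2m}(W_i',W_i'\cap F_i;\Q)\simeq H_{2m}(W_{i+1}',W_{i+1}'\cap F_i^+;\Q).
$$
The spaces $\mathcal A_i$ and $\mathcal A_{i+1}$ have the same image in this group, and $\mathcal A_{i+1}$ injects into it for dimension reasons. The class of $V_i'$ maps to zero, and it is non-zero in $\mathcal A_i$ because $V_i'$ has positive degree. Thus $\dim\mathcal A_i$ never increases and drops infinitely often, which is impossible.
\end{proof}

\section{\textbf{Ample divisors on rationally connected fibrations}}

In this section we write every relatively ample divisor as a combination of free divisors of bounded degree. The polarisation used to measure the degree depends on the divisor.

\begin{thm}\label{t-dec}
Fix a normal projective variety $T$, a very ample divisor $H_T$ and a $\Q$-Cartier divisor $\Lambda$ on it. Fix also $d$, $\epsilon>0$ and a DCC set $\Phi\subset[0,1]\cap\Q$.

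Let $g\colon(Y,\Gamma)\to T$ be an $\epsilon$-lc Calabi--Yau fibration with rationally connected general fibres. Assume that $n=\dim Y\le d$, that the coefficients of $\Gamma$ are in $\Phi$, and that $K_Y+\Gamma\sim_\Q g^*\Lambda$. Then each ample$/T$ $\Q$-divisor $L$ on $Y$ can be written as
$$
L\sim_\Q a_1N_1+\dots+a_kN_k+g^*L_T,
$$
with $a_j\in\Q_{>0}$ and $N_j$ free Cartier divisors, so that for $N=g^*H_T+\sum N_j$:

$(1)$ $k$ and $N^n$ are bounded;

$(2)$ a bounded multiple $H$ of $N$ is very ample, $H-g^*\Lambda$ is ample, and $\deg\Supp\Gamma$ is bounded.
\end{thm}

Two lemmas are needed. The first lets us apply induction to the base of a Fano type fibration.

\begin{lem}\label{l-adj}
Fix $d,\epsilon,\Phi$ as above. There are $\epsilon'>0$ and a DCC set $\Phi'\subset[0,1]\cap\Q$ with the following property. Let $\pi\colon(V,\Gamma)\to S$ be an $\epsilon$-lc Calabi--Yau fibration with $\dim V\le d$, with coefficients in $\Phi$, and with $-K_V$ big$/S$. Then
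$$
K_V+\Gamma\sim_\Q\pi^*(K_S+\Gamma_S)
$$
for some $\epsilon'$-lc pair $(S,\Gamma_S)$ with coefficients in $\Phi'$.
\end{lem}

\begin{proof}
We use the canonical bundle formula \cite{A05}. The discriminant divisor on $S$ has coefficients in a fixed DCC set by the ACC for lc thresholds \cite{HMX14}. Its singularities are controlled by Theorem \ref{t-base}~(1). So it suffices to show that $m\mathbf M$ is $\Q$-linearly equivalent to a free b-divisor for a bounded $m\ge2$, where $\mathbf M$ is the moduli part. We then add $\frac1m$ times a general member to the discriminant.

The class of $\mathbf M$ depends only on the crepant birational class of the generic fibre. Replace this fibre by its anticanonical model $(F,\Gamma_F)$, which is an $\epsilon$-lc Fano variety over $\C(S)$. The coefficients of $\Gamma_F$ lie in a fixed finite set by the global ACC \cite{HMX14}. By \cite{B21}, a bounded multiple of $-K_F$ embeds $(F,\Gamma_F)$ in a projective space with bounded degree, and a bounded multiple of $K_F+\Gamma_F$ is trivial.

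Stratify the relevant Hilbert schemes. We obtain finitely many families of klt Calabi--Yau pairs over smooth varieties $\mathcal H$, each with a simultaneous log resolution, such that $(F,\Gamma_F)$ is pulled back from one of them by a rational map $S\bir\mathcal H$. By Theorem \ref{t-bsa}, each $\mathcal H$ has a compactification $\overline{\mathcal H}$ on which the moduli part descends to a divisor $M_{\mathcal H}$ with $mM_{\mathcal H}$ free. One $m$ works for all the families.

The moduli part is given by the canonical extension of a Hodge line bundle \cite[\S8.4]{K}. It therefore commutes with pullback by any morphism to $\overline{\mathcal H}$ whose image meets $\mathcal H$. Hence $\mathbf M$ is the pullback of $M_{\mathcal H}$, and we are done.
\end{proof}

\begin{lem}\label{l-geo}
Fix $d,r$ and $\epsilon>0$. Let $W$ be a smooth projective variety of dimension at most $d$ and degree at most $r$, and let $\Sigma$ be a reduced snc divisor of degree at most $r$. Let $0\le\Theta\le(1-\epsilon)\Sigma$ be a $\Q$-divisor with $K_W+\Theta$ big, and let $(Y,\Theta_Y)$ be its lc model. Then
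$$
K_Y+\Theta_Y\sim_\Q a_1N_1+\dots+a_kN_k,
$$
where $k$ is bounded, $a_j\in\Q_{>0}$, and the $N_j$ are free divisors whose traces on $W$ have bounded degree.
\end{lem}

\begin{proof}
We may take $\epsilon$ rational. By Noetherian induction, it is enough to treat the general fibres of one log smooth family, and we may pass to a finite cover of its base. So assume that the components of $\Sigma$ are defined over the base.

Work first on the geometric generic fibre. The divisors $K_W+\Theta$, with $\Theta$ a vertex of the cube $0\le\Theta\le(1-\epsilon)\Sigma$, have a finitely generated multigraded section ring \cite[Theorem 8.10]{DHP}. By \cite[\S4]{ELMNP} (see also \cite[\S3]{KKL}), there are a resolution $q$ of $W$ and finitely many rational simplices as follows. The simplices contain every rational $\Theta$ in the cube with $\kappa(K_W+\Theta)\ge0$, and on each of them
$$
q^*(K_W+\Theta)=P(\Theta)+F(\Theta).
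$$
Here $F(\Theta)\ge0$ is the asymptotic fixed part, $P(\Theta)$ is semi-ample, and both are affine in $\Theta$. Choose $m_0$ such that $m_0P(\Theta_j)$ is free at every vertex $\Theta_j$ of these simplices. After shrinking the base, $q$, these decompositions and this freeness extend to all fibres.

Now let $K_W+\Theta$ be big on a closed fibre. By \cite[Theorem 1.8]{HMX13} it is big on the generic fibre, with the same plurigenera. By upper semicontinuity, $mP(\Theta)$ has on the closed fibre at least as many sections as on the generic one. So it accounts for all sections of $m(K_W+\Theta)$ when $m$ is sufficiently divisible, and $P(\Theta)$ is the pullback of $K_Y+\Theta_Y$.

Write $P(\Theta)$ as a positive combination of some of the $N_j=m_0P(\Theta_j)$. These $N_j$ are free and numerically trivial over $Y$, so they descend to free divisors on $Y$. Their traces on $W$ have degree at most that of $m_0(K_W+\Theta_j)$.
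\end{proof}

\begin{proof}[Proof of Theorem \ref{t-dec}]
\emph{Step 1.} We first note that $(1)$ implies $(2)$. The divisor $N$ is free and positive on every curve, hence ample. Choose $c_0$ with $c_0H_T-\Lambda$ ample. By Kawamata--Viehweg vanishing, $mN$ has no higher cohomology for $m>c_0$. So $H=(c_0+n+2)N$ is very ample by Castelnuovo--Mumford regularity \cite[Example 1.8.22]{Laz}. Finally, $\Gamma\equiv g^*\Lambda-K_Y$ has bounded degree because $(K_Y+(n-1)H)\cdot H^{n-1}\ge-2$.

We prove $(1)$ by induction on $d$, for all $\epsilon$ and $\Phi$ at once. We may assume $\epsilon\le\frac12$. In Steps 2 and 3, after decreasing $\epsilon$ to a fixed positive number, we construct a crepant model $(Y_0,\Gamma_0)\to(Y,\Gamma)$ with $\Gamma_0\ge0$, and a $\Q$-factorial $(Y_2,\Gamma_2)$ isomorphic to it in codimension one over $T$, such that:

\medskip
$(*)$ $Y_2$ has bounded degree. The transform $L_2$ of the pullback of $L$ satisfies $L_2\sim_\Q D+g^*L_T'$ for some $D\ge0$. The divisors $g^*H_T$ and $\Supp(\Gamma_2+D)$ have bounded degree.
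\medskip

\noindent All morphisms to $T$ are denoted by $g$.

\emph{Step 2.} Suppose that $g$ is birational. Let $Y_2=Y_0$ be a small $\Q$-factorialisation of $Y$, and apply Theorem \ref{t-ft} to $Y_2\to T$. The pair $(T,g_*\Gamma)$ is klt, so $T$ has a small $\Q$-factorialisation. Hence finitely many fixed prime divisors span the Weil $\Q$-divisors on $T$ modulo the $\Q$-Cartier ones.

Take a hypersurface section $D_T$ of bounded degree containing these divisors and the images of the $g$-exceptional divisors. Modulo a pullback from $T$, the divisor $L_2$ is supported in $g^{-1}D_T$. Adding a multiple of $g^*D_T$ makes it effective, and $(*)$ follows.

\emph{Step 3.} Suppose that $\dim Y>\dim T$. If $\Gamma$ has a horizontal component, let $Y_0$ be a small $\Q$-factorialisation. Otherwise the general fibre is uniruled with torsion canonical class, so it is not canonical. In this case let $Y_0$ be a $\Q$-factorial model extracting one horizontal divisor of log discrepancy less than $1$. Its coefficient in $\Gamma_0$ lies in a fixed finite set by Theorem \ref{t-base}~(2), and we add this set to $\Phi$. In both cases $K_{Y_0}$ is not pseudo-effective$/T$.

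Let $L_0$ be the pullback of $L$, and let $\lambda>0$ be the least number with $K_{Y_0}+\lambda L_0$ pseudo-effective$/T$. By \cite{BCHM}, $\lambda$ is rational, and an LMMP$/T$ on $K_{Y_0}+\lambda L_0$ ends with a model $Y_1$ carrying a contraction $\pi\colon Y_1\to S/T$ such that
$$
K_{Y_1}+\lambda L_1\sim_\Q\pi^*L_S,\qquad L_S\text{ is ample}/T,\qquad\dim S<n.
$$
The pair $(Y_1,\Gamma_1)$ is crepant to $(Y,\Gamma)$, and $-K_{Y_1}\sim_\Q\lambda L_1/S$ is big$/S$. By Lemma \ref{l-adj}, the induction hypothesis applies to $S\to T$ and $L_S$. It gives $L_S\sim_\Q\sum b_jM_j/T$, with $b_j>0$ and $M_j$ free, together with a bounded polarisation of $S$.

Let $\mu\colon Y_2\to Y_1$ be a $\Q$-factorial model extracting exactly the divisors $E_l$ contracted by $Y_0\bir Y_1$. It exists by \cite{BCHM} because $a(E_l,Y_1,\Gamma_1)\le1$. Apply Theorem \ref{t-ft} first to $\pi$ and then to $\mu$. We find that $Y_2$, $\Supp\Gamma_2$, $\sum E_l$, $g^*H_T$ and the $\mu^*\pi^*M_j$ all have bounded degree.

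The map $Y_0\bir Y_1$ is $(K_{Y_0}+\lambda L_0)$-negative, and $-K_{Y_2}\sim_\Q\Gamma_2/T$. Therefore
$$
\lambda L_2\sim_\Q\Gamma_2+\sum e_lE_l+\sum b_j\mu^*\pi^*M_j/T
$$
with $e_l\ge0$. This gives $(*)$.

\emph{Step 4.} Fix $c_1$ such that $\Lambda+\frac{c_1}2H_T$ is ample, and take a general $A_T\in|c_1H_T|$. For a small rational $\eta>0$, put
$$
\Theta_2=\Gamma_2+\tfrac12g^*A_T+\eta D.
$$
Then $(Y_2,\Theta_2)$ is $\frac\epsilon2$-lc. Up to $\Q$-linear equivalence, the transform of $K_{Y_2}+\Theta_2$ on $Y_0$ is the pullback of the ample divisor
$$
\eta L+g^*(\Lambda+\tfrac12A_T-\eta L_T')
$$
on $Y$. So $Y$ is the lc model of $(Y_2,\Theta_2)$.

By $(*)$, the pair $(Y_2,\Theta_2)$ has a log resolution $W$ in a bounded family. Let $\Theta$ be the birational transform of $\Theta_2$ plus $1-\frac\epsilon2$ times the reduced exceptional divisor. Then $Y$ is also the lc model of $(W,\Theta)$, and Lemma \ref{l-geo} gives the decomposition of $L$. The trace of $N$ on $W$ has bounded degree, hence bounded volume, and $N^n$ is at most this volume.
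\end{proof}

\section{\textbf{A lower bound for volumes of valuations}}

Here is the idea behind Theorem \ref{t-vol}. An ample divisor on $X$ gives, through Theorem \ref{t-dec}, a combination $\sum a_jN_j$ of free divisors on a bounded variety $W$. It suffices to bound the order along $v$ of the base locus that each $|N_j|$ acquires on $X$. The difficulty is that the ratios of the $a_j$ are unbounded. We therefore treat the $N_j$ one at a time, in order of decreasing $a_j$. The next lemma separates $N_j$ from the earlier divisors, with an error that does not depend on their coefficients.

\begin{lem}\label{l-split}
Fix $n$ and $r$. There is an integer $c$ with the following property. Let $W$ be smooth and projective of dimension $n$, and let $H$ be very ample with $H^n\le r$. Let $N$ be a free divisor with $H-N$ nef, and let $\pi\colon W\to S$ be the contraction it defines. Put $M=K_W+mH$, where $m$ is an integer with $n<m\le r$.

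Let $Q$ be the pullback of any Cartier divisor on $S$. Then for each $D\in|Q+M|$ and each divisorial valuation $v$, there is $D'\in|Q+cN|$ such that
$$
v(D')\le v(D)+c\,a(v,W)
$$
and
$$
u(D')\ge u(D)-c\,a(u,W)\quad\text{for every divisorial valuation }u.
$$
\end{lem}

\begin{proof}
\emph{Step 1.} Put $K=\C(W)$ and $K_0=\C(S)$; the latter is algebraically closed in $K$. Call $\phi\in K$ \emph{bounded} if it is zero or its polar divisor has bounded degree. This property is preserved by a bounded number of field operations. By \eqref{e-izumi}, a non-zero bounded $\phi$ satisfies $|u(\phi)|\le C\,a(u,W)$ for all $u$.

Write $N=\pi^*N_S$, with $N_S$ ample and free. Kodaira vanishing gives $R^i\pi_*\cO_W(M)=0$ and $H^i(W,M-iN)=0$ for $i>0$. So $\pi_*\cO_W(M)$ is $0$-regular with respect to $N_S$, hence globally generated. It is non-zero because $D$ exists, so we may take $M$ effective. Both $\deg M$ and $h^0(M)$ are bounded.

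Choose $m_1,\dots,m_t\in H^0(W,M)\subset K$ forming a $K_0$-basis of the generic stalk of $\pi_*\cO_W(M)$. Then $t$ and the $m_k$ are bounded, and
$$
D=\dv(s)+Q+M,\qquad s=\sum s_km_k,\qquad s_k\in K_0.
$$

\emph{Step 2.} Choose a transcendence basis $x_1,\dots,x_n$ of $K$ made of bounded functions, such that $x_{e+1},\dots,x_n$ is a transcendence basis of $K_0$. Ratios of sections of $N$ and of $H$ provide one. Put
$$
\omega=\frac{dx_1}{x_1}\wedge\dots\wedge\frac{dx_n}{x_n},\qquad\delta_l=x_l\frac{\partial}{\partial x_l}\quad(1\le l\le e).
$$
The poles of $\omega$ on $W$ have bounded degree, hence so do its zeros.

For $\phi\in K^*$, the form $(\delta_l\phi/\phi)\,\omega$ is obtained from $\omega$ by replacing $dx_l/x_l$ with $d\phi/\phi$. It thus has at most simple poles on every smooth model. This gives
\begin{equation}\label{e-der}
u(\delta_l\phi)-u(\phi)\ge-a(u,W)-u(\dv_W\omega)\ge-C\,a(u,W).
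\end{equation}
On $W$, the poles of that form lie in the supports of $\dv\phi$ and the $\dv x_j$. So $\delta_l\phi$ is bounded whenever $\phi$ is.

\emph{Step 3.} The common kernel of the $\delta_l$ is $K_0$. Consider the $K$-span of the vectors $(\delta^\alpha m_1,\dots,\delta^\alpha m_t)$ with $|\alpha|\le j$. It grows strictly with $j$ until it becomes stable under the $\delta_l$.

The stable span is $K^t$. Otherwise its annihilator is non-zero and also stable. Take a non-zero vector in it with the fewest non-zero entries, scaled so that one entry is $1$. This vector is killed by every $\delta_l$, so it is a $K_0$-linear relation among the $m_k$, a contradiction.

Hence $\det(\delta^{\alpha_i}m_k)\ne0$ for some $\alpha_1,\dots,\alpha_t$ with $|\alpha_i|<t$. Cramer's rule gives
\begin{equation}\label{e-cramer}
s_k=\sum_ic_{ki}\,\delta^{\alpha_i}s
\end{equation}
with bounded $c_{ki}$. Together with \eqref{e-der}, this shows that $u(s_k)\ge u(s)-C\,a(u,W)$ for all $u$ and $k$.

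Choose $k$ with $v(s_km_k)\le v(s)$, and put $D_1=\dv(s_k)+Q$. Using $\dv(m_k)+M\ge0$ and applying \eqref{e-izumi} to $M$, we get
$$
v(D_1)\le v(D),\qquad u(D_1)\ge u(D)-C\,a(u,W)\quad\text{for all }u.
$$

\emph{Step 4.} It remains to make $D_1$ effective. Its negative part is vertical$/S$, and has bounded coefficients by the last inequality.

Let $P$ be a prime divisor on $W$ that does not occur in $M$, in $\dv_W\omega$, in any $\dv x_j$, or among the poles of the $c_{ki}$. The $x_j$ are \'etale coordinates at the generic point of $P$, so the $\delta_l$ preserve $\cO_{W,P}$. Let $h\in K_0$ be a local equation of $Q$ there. Then $hs\in\cO_{W,P}$. Multiplication by $h$ commutes with the $\delta_l$, so \eqref{e-cramer} gives $hs_k\in\cO_{W,P}$. Thus $P$ is not in the negative part of $D_1$, and this negative part has bounded degree.

Now let $P$ be a vertical$/S$ prime divisor. Under the morphism given by $|N|$, its image is a proper subvariety of the image of $W$, of degree at most $\deg P$. A subvariety of projective space is cut out set-theoretically by hypersurfaces of its own degree. So $P$ lies in a member of $|(\deg P)N|$.

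Consequently $D_1+D_2\ge0$ for some $D_2\in|c'N|$ with $c'$ bounded, and $v(D_2)\le C\,a(v,W)$ by \eqref{e-izumi}. Take $c\ge\max\{c',C\}$, and let $D'$ be $D_1+D_2$ plus a general member of $|(c-c')N|$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t-vol}]
Constants may depend on $(Y,\Gamma)\to T$ and on the hyperplane class $H_T$, but not on $X$ or $v$. Let $x$ be the centre of $v$, and put
$$
\theta=a(v,Y,\Gamma)+v(R_X)+\sum_Pa(P,Y,\Gamma)\,v(P).
$$

\emph{Step 1.} Take a general hyperplane section of a normal projective compactification of $X$. It misses $x$, and its birational transform $L$ on $Y$ is a big prime divisor. Let $Y'$ be the lc model of $(Y/T,\Gamma+\eta L)$ for a small rational $\eta>0$, which exists by \cite{BCHM}. Then $(Y',\Gamma')$ is crepant to $(Y,\Gamma)$, the transform $L'$ is ample$/T$, and $u(L')\le u(L)$ for all $u$.

Apply Theorem \ref{t-dec} to $(Y',\Gamma')$ and $L'$, and put $N_0=g^*H_T$. There is a log resolution $W$ of $(Y',\Gamma')$ with a very ample divisor $H$ such that $H^n$ is bounded and $H-N_j$ is nef for $0\le j\le k$. Here the $N_j$ have been pulled back to $W$. Let $G\ge0$ be the pullback of $L'$. After reordering,
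$$
G\sim_\Q a_1N_1+\dots+a_kN_k+g^*L_T,\qquad a_1\ge\dots\ge a_k>0.
$$
By the choice of $L$, every component of $G_X$ through $x$ is exceptional$/Y$. If $(Y,\Gamma)$ is $\epsilon$-lc, its crepant boundary on $W$ is snc with coefficients at most $1-\epsilon$. Hence
\begin{equation}\label{e-comp}
\epsilon\,a(u,W)\le a(u,Y,\Gamma)\quad\text{for all }u.
\end{equation}

For a $\Q$-divisor $D$ on $W$, define
$$
b(D)=v(D_X)-v(D).
$$
This is linear in $D$ and vanishes on principal divisors. It is non-negative when $D$ is semi-ample, since we can then take $D\ge0$ with $v(D)=0$. Also $b(N_0)\le v(R_X)\le\theta$.

\emph{Step 2.} We claim that for $1\le j\le k$,
\begin{equation}\label{e-ind}
b(N_j)\le C\,b(N)+C\theta,\qquad\text{where }N=N_0+\dots+N_{j-1}.
\end{equation}
Rescale $G$, the $a_l$ and $L_T$ so that $a_j=1$. Cartier divisors form a lattice in $N^1(T)$. So there is a Cartier divisor $Q_T$ such that $Q_T-L_T$ and $CH_T-(Q_T-L_T)$ are ample. Put
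$$
Q=g^*Q_T+\sum_{1\le l<j}\lceil a_l\rceil N_l,\qquad M=K_W+(n+k+1)H.
$$
We may take $Q$ to be a pullback under the contraction defined by $N$.

Since $a_l\le1$ for $l\ge j$, the divisor $Q+(k+1)H-G$ is ample. By Nadel vanishing, $\cJ(G)\otimes\cO_W(Q+M)$ is globally generated \cite[Proposition 9.4.26]{Laz}. For sufficiently divisible $p$, subadditivity gives $\cO_W(-pG)=\cJ(pG)\subseteq\cJ(G)^p$, so $v(\cJ(G))\le v(G)$. A general section therefore defines $D\in|Q+M|$ with
$$
v(D)\le v(G),\qquad u(D)\ge u(G)-a(u,W)\quad\text{for all }u.
$$
Lemma \ref{l-split} and \eqref{e-comp} now give $D'\in|Q+cN|$ with
$$
v(D')\le v(G)+C\,a(v,Y,\Gamma),\qquad u(D')\ge u(G)-C\,a(u,Y,\Gamma).
$$

Recall that $D'\ge0$ and that the components of $G_X$ through $x$ are exceptional$/Y$. So near $x$ we have
$$
D'_X\ge G_X-C\sum_Pa(P,Y,\Gamma)P.
$$
It follows that $b(Q)+c\,b(N)=b(D')\ge b(G)-C\theta$. On the other hand,
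\begin{align*}
b(G)-b(Q)&=\sum_{l\ge j}a_lb(N_l)-\sum_{1\le l<j}(\lceil a_l\rceil-a_l)b(N_l)-b(g^*(Q_T-L_T))\\
&\ge b(N_j)-C\,b(N).
\end{align*}
These two inequalities prove \eqref{e-ind}.

\emph{Step 3.} Put $N'=N_0+\dots+N_k$, which is free and big. Since $k$ is bounded, \eqref{e-ind} gives $b(N')\le C\theta$ by induction on $j$.

Choose $D_0\in|N'|$ with $v(D_0)=0$. For sufficiently divisible $m$, let $\psi$ be a local equation of $m(D_0)_X$ at $x$, so that $v(\psi)=m\,b(N')$. Multiplication by $\psi$ embeds $H^0(W,mD_0)$ in $\cO_{X,x}$. For each non-zero $\phi\in H^0(W,mD_0)$, the inequalities \eqref{e-izumi} and \eqref{e-comp} give
$$
v(\psi\phi)=m\,b(N')+v(\dv\phi+mD_0)<Cm\theta.
$$
So $H^0(W,mD_0)$ injects into $\cO_{X,x}/\{\phi\mid v(\phi)\ge Cm\theta\}$. Letting $m\to\infty$, we obtain
$$
\vol_X(v)(C\theta)^n\ge (N')^n\ge1.\qedhere
$$
\end{proof}

\section{\textbf{Proof of Theorems \ref{t-main} and \ref{t-klt} and Corollary \ref{c-vertical}}}

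We first complete the variety $F$ of Definition \ref{d-adm} to a Calabi--Yau fibration, which stays fixed during the LMMP. We then show that on every model $X_i$, each term in the bracket of Theorem \ref{t-vol} is at most a fixed multiple of $a(v,X_i)$. This bounds the local volumes from below, and section 3 applies. The dlt case follows by special termination.

\subsection*{The klt case}

\begin{lem}\label{l-model}
Let $T$ be a variety, and let $F$ be a geometrically integral variety of Calabi--Yau type over $\C(T)$. Then there is a Calabi--Yau fibration $(Y,\Gamma)\to\overline T$ such that $Y$ is $\Q$-factorial, $\overline T$ is birational to $T$, and the generic fibre is isomorphic to $F$ in codimension one.
\end{lem}

\begin{proof}
Extend $F$ to a contraction $Y_0\to T_0$ of normal projective varieties, and let $\Gamma_0$ be the closure of $\Gamma_F$. Fix a rational $\eta\in(0,1)$ smaller than all log discrepancies of $(F,\Gamma_F)$. On a log resolution of $(Y_0,\Gamma_0)$, take as boundary the transform of $\Gamma_0$ plus $1-\eta$ times the reduced exceptional divisor.

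By \cite{BCHM}, an LMMP$/Y_0$ leads to a $\Q$-factorial klt pair whose generic fibre is small and crepant over $(F,\Gamma_F)$. By \cite[Theorem 5.2~(1)]{B12}, a further LMMP$/T_0$ ends with a good log minimal model $(Y,\Gamma)$, and it does not change the generic fibre. Let $Y\to\overline T/T_0$ be the contraction defined by $K_Y+\Gamma$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t-klt}]
\emph{Step 1.} We may assume that $n=\dim X\ge2$. Put $U=X\setminus\Supp E$, and let $U\to T$ and $F$ be as in Definition \ref{d-adm}. Take $(Y,\Gamma)\to\overline T$ from Lemma \ref{l-model}, and let $R$ be as in Theorem \ref{t-vol}.

Let $\mathcal P$ be the finite set of prime divisors on $X$ that are exceptional$/Y$ or occur in $R_X$. A member of $\mathcal P$ that meets $U$ does not dominate $T$.

Choose an effective Cartier divisor $G_Z$ on $Z$ which has affine complement and does not contain the image of $f\colon X\to Z$. The part $T^\circ$ of $T$ over this complement is affine. Pick a non-zero $h\in\cO(T^\circ)$ vanishing on the images of the members of $\mathcal P$ that meet $U$. For $m\gg0$, the divisor
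$$
\dv(h)+m(E+f^*G_Z)\sim_\R m(tK_X+D)/Z
$$
is effective and contains every member of $\mathcal P$. Replacing $E$ by this divisor, we may assume that all members of $\mathcal P$ are components of $E$.

\emph{Step 2.} Suppose that some LMMP$/Z$ on $K_X+B$ is infinite. Start from a small $\Q$-factorialisation, and run an LMMP over the base of each successive contraction, as in \cite[Remark 2.9]{B12}. This produces an infinite LMMP of $\Q$-factorial klt pairs. After dropping finitely many steps, it is a sequence of log flips $X_i\bir X_{i+1}$, $i\ge1$.

The map $X\bir X_1$ extracts no divisor. So the relation $E_1\sim_\R tK_{X_1}+D_1/Z$ holds on $X_1$. Moreover, every prime divisor on $X_i$ that is exceptional$/Y$ or occurs in $R_{X_i}$ is a component of $E_i$.

\emph{Step 3.} Let $v$ be a divisorial valuation with a centre on $X_i$. From now on, $C$ is independent of $i$ and $v$. We have
\begin{equation}\label{e-mono}
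0<a(v,X_1,B_1)\le a(v,X_i,B_i)=a(v,X_i)-v(B_i).
\end{equation}
Since $(X_1,B_1)$ is klt, each fixed divisor $G$ on a fixed resolution of $X_1$ satisfies
\begin{equation}\label{e-fixed}
|v(G)|\le C\,a(v,X_1,B_1)\le C\,a(v,X_i).
\end{equation}
Choose a resolution of $X_1$ that maps to $Y$, and apply this to the difference of the two crepant boundaries on it. We get $a(v,Y,\Gamma)\le C\,a(v,X_i)$.

For an $\R$-divisor $G_1$ on $X_1$ with transform $G_i$, put $\tau(G_1)=v(G_i)-v(G_1)$. This is linear in $G_1$ and vanishes when $G_1\sim_\R0/Z$. By \eqref{e-mono},
$$
|\tau(K_{X_1}+B_1)|=a(v,X_i,B_i)-a(v,X_1,B_1)\le a(v,X_i).
$$
By \eqref{e-mono} we also have $v(B_i)\le a(v,X_i)$. Together with \eqref{e-fixed}, this gives $|\tau(G_1)|\le C\,a(v,X_i)$ for each component $G_1$ of $B_1$.

Now $E_1\sim_\R t(K_{X_1}+B_1)+(D_1-tB_1)/Z$, and the last term is supported in $\Supp B_1$. Therefore
$$
v(E_i)=v(E_1)+\tau(E_1)\le C\,a(v,X_i).
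$$

\emph{Step 4.} By Steps 2 and 3, the bracket in Theorem \ref{t-vol}, computed on $X_i$, is at most $C\,a(v,X_i)$. Hence $\nvol(x,X_i)\ge c/C^n$ for all $i$ and all closed points $x\in X_i$. This contradicts Proposition \ref{p-term}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t-main} $(1)$ and Corollary \ref{c-vertical}]
For the theorem, apply Theorem \ref{t-klt} with $E=B+A\sim_\R-K_X/Z$.

In the corollary, the generic fibre $F$ carries a klt $\R$-boundary with $\R$-linearly trivial log canonical divisor. We can perturb it to a rational boundary with the same properties, so $F$ is of Calabi--Yau type. Then $X\setminus\Supp(B+A)$ is admissible$/Z$, with $T=Z$.
\end{proof}

\subsection*{The dlt case}

\begin{proof}[Proof of Theorem \ref{t-main} $(2)$]
Suppose that $X=X_1\bir X_2\bir\cdots$ is an infinite LMMP. For $i\gg0$, the steps are flips whose flipping loci contain no lc centre of $(X_i,B_i)$. Count $X$ itself as an lc centre. Among the centres that survive the LMMP, let $S$ be one of least dimension whose transforms $S_i$ meet infinitely many flipping loci. Define $B_{S_i}$ and $\Delta_{S_i}$ by adjunction from $B_i$ and $B_i+A_i$.

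We use the standard special termination argument; see \cite{F} and \cite[Remark 2.10]{B12}. For $i\gg0$, the maps $S_i\bir S_{i+1}$ are isomorphisms in codimension one. They lift to an infinite LMMP$/Z$ on $K_{S'}+B_{S'}$, where $S'$ is a small $\Q$-factorialisation of one such $S_i$. By the choice of $S$, its steps take place away from $\rddown{B_{S'}}$. It is therefore an LMMP for the klt pair $(S',B_{S'}-\rddown{B_{S'}})$.

We have $\Delta_{S'}\sim_\R-K_{S'}/Z$. So Theorem \ref{t-klt} gives a contradiction once we show that $U'=S'\setminus\Supp\Delta_{S'}$ is admissible$/Z$.

Let $P$ be a prime divisor on $U'$. The pairs $(S,\Delta_S)$ and $(S_i,\Delta_{S_i})$ are crepant, so
$$
1=a(P,S,\Delta_S)\le a(P,S,B_S)\le a(P,S_i,B_{S_i})=1.
$$
If the exceptional locus of the $j$-th step contained the centre of $P$, that step would strictly increase $a(P,S_j,B_{S_j})$. Hence $S\bir S_i$ is an isomorphism at the generic point of the centre of $P$, and $P$ is a prime divisor on $U=S\setminus\Supp\Delta_S$.

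Let $U\to T$ and $F$ be as in Definition \ref{d-adm}. The map $U'\bir T$ is defined in codimension one. It is a morphism because $U'$ is normal and $T$ is affine over $Z$. Its generic fibre maps birationally to $F$ without contracting any divisor. Thus $U'$ is admissible$/Z$.
\end{proof}

\end{document}
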